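\documentclass{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{{\mathbf R}}
\newcommand{\CC}{{\mathbf C}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\CAT}{{\mathrm{CAT}}}
\newcommand{\lk}{{\mathrm{lk}}}
\newcommand{\Stab}{{\mathrm{Stab}}}
\newcommand{\marks}{{\mathcal M}}
\newcommand{\res}{{\mathcal R}}

\title{Virtual specialness of Artin groups of FC type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F36; Secondary 20F65}

\begin{document}

\begin{abstract}
We prove that an Artin group of FC type is virtually special exactly when every triangle of its defining graph has two edges labeled $2$. The same criterion holds for all defining graphs without hyperbolic triangles. In particular, every triangle-free Artin group virtually embeds into a right-angled Artin group, and acts properly on a finite-dimensional $\CAT(0)$ cube complex.
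\end{abstract}

\maketitle

\section{Introduction}

This paper addresses the problem of Fr\'ed\'eric Haglund and Daniel Wise whether Artin groups are virtually special (\cite[Problem 9.4]{HW2}). We settle it for Artin groups of FC type, and somewhat beyond. A triangle of the defining graph with labels $p,q,r$ will be called \emph{reducible} if at least two of the labels equal $2$, and \emph{hyperbolic} if $\frac1p+\frac1q+\frac1r<1$. The other terms are explained in Section \ref{Sec-Prelim}.

\begin{theorem}\label{main}
Let $A$ be an Artin group whose defining graph $\Gamma$ has no hyperbolic triangle, for instance, an Artin group of FC type. The following are equivalent:
\begin{enumerate}
\item every triangle of $\Gamma$ is reducible;
\item $A$ is virtually the fundamental group of a special cube complex;
\item a finite-index subgroup of $A$ embeds into a finitely generated right-angled Artin group.
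\end{enumerate}
\end{theorem}

The hypothesis also holds whenever all labels are at most $3$. The main content of the theorem is that (1) implies (3). This applies to every triangle-free graph, with arbitrary labels, and to every even Artin group of FC type.

Thomas Haettel raised the question whether Artin groups act properly on $\CAT(0)$ cube complexes, or at least have the Haagerup property (cf.~\cite{Ha3}). Xiaolei Wu and Shengkui Ye asked whether they are virtually RFRS (\cite{WY}). For the groups above, the answers are positive:

\begin{cor}\label{mainCor}
If every triangle of $\Gamma$ is reducible, then $A$ acts properly on a locally finite, finite-dimensional $\CAT(0)$ cube complex. Moreover, $A$ has the Haagerup property, is virtually RFRS, and is linear over $\ZZ$.
\end{cor}

The closest earlier results are the following. When $\Gamma$ is a tree, $A$ is the group of a connected sum of torus links (\cite{Bru}). It is then virtually special by the work on graph manifolds of Yi Liu (\cite{Li}), and of Piotr Przytycki and Wise (\cite{PW}). Haettel constructed proper cubical actions for some further families of triangle-free graphs (\cite{Ha2}). Residual finiteness, which follows from virtual specialness, was proved for even Artin groups of FC type in \cite{BMP}, and for a large family of triangle-free graphs by Katherine Goldman (\cite{Go}). In the negative direction, very few Artin groups are known to be virtually cocompactly cubulated, and a path with two edges labeled $3$ already gives one that is not (\cite{HJP,Ha1}). So the complex in Theorem \ref{main} cannot be compact in general. Recently Wu and Ye showed that virtual specialness fails for pure braid groups (\cite{WY}), which turns the problem of Haglund and Wise into one of classification.

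We prove no positive result for graphs with hyperbolic triangles. Our obstruction (Proposition \ref{obstruction}) applies to every graph, so the remaining part of the classification is:

\begin{question}
Is $A$ virtually special whenever every triangle of $\Gamma$ is reducible or hyperbolic?
\end{question}

Our proof of (1) $\Rightarrow$ (3) starts from the idea of Liu's cubulation of graph manifolds in \cite{Li}. There a Seifert fibered piece acts on the product of the universal cover of its base with a Euclidean space of large dimension, whose coordinates are cohomology classes defined on the whole manifold. The extra dimensions cost cocompactness, but they reconcile the product structures of neighboring pieces. A further family of hyperplanes, of cut type, records how the pieces are assembled. For us the Seifert pieces are the dihedral Artin subgroups, and the cohomology classes are indexed by the reflections of a finite quotient of the Coxeter group. The cut-type hyperplanes are those of the Deligne complex.

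The new difficulty is that the pieces are not arranged along a tree, so their cubulations cannot simply be glued. Instead we extend the base of each piece over the whole group, by constructing a virtual retraction onto each dihedral Artin subgroup with control on the neighboring parabolic subgroups. For even labels one can just kill generators. In general the retraction comes from a finite cover in which certain Coxeter walls have connected intersections, together with a parity correction. The retractions and the cohomology classes give an action of $A$ on a product of trees. This action is usually far from faithful, but it tells apart the hyperplanes of the Deligne complex at any vertex. Adding one generator for each type of hyperplane then produces an embedding.

Section \ref{Sec-Prelim} collects the results that we quote. Section \ref{Sec-Sep} contains an embedding criterion and the virtual retractions. The virtual embedding into a right-angled Artin group is built in Section \ref{Sec-Cub}. Section \ref{Sec-Obs} treats the obstruction, by adapting an argument of Pierre Py for K\"ahler groups (\cite{Py}). The proofs are assembled in Section \ref{Sec-mainProof}.

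\section{Preliminaries}\label{Sec-Prelim}

We fix notation and state the known results to be used. General references are \cite{Da} for Coxeter groups and \cite{HW1} for cube complexes.

\subsection{Artin groups and Coxeter groups}\label{Subsec-Artin}
Let $\Gamma$ be a finite simplicial graph with vertex set $S$, each edge $\{s,t\}$ carrying an integer label $m_{st}\geq2$. The \emph{Artin group} $A$ is generated by $S$, with one relation
$$sts\cdots\,=\,tst\cdots\qquad(m_{st}\textrm{ letters on each side})$$
for each edge. Adding the relations $s^2=1$ gives the \emph{Coxeter group} $W$. We write $\lk(s)$ for the set of neighbors of $s$ in $\Gamma$.

Let $K$ stand for either $A$ or $W$. For $J\subset S$, the subgroup $K_J$ generated by $J$ is the Artin or Coxeter group of the induced subgraph, and $K_J\cap K_{J'}=K_{J\cap J'}$ (\cite{vdL,Da}). We abbreviate $K_{\{s\}}$ as $K_s$. The group $A$ has \emph{FC type} if $W_Q$ is finite for every clique $Q$ of $\Gamma$.

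A \emph{panel} of type $u\in S$ is a coset $wW_u=\{w,wu\}$, regarded as an edge of the Cayley graph of $W$. Its \emph{reflection} is $wuw^{-1}$. For an edge $\{u,v\}$ of $\Gamma$, a coset $wW_{\{u,v\}}$ spans a cycle of $2m_{uv}$ panels, called a \emph{polygon}. Two distinct panels of a polygon have the same reflection if and only if they are opposite.

An edge $B=\{s,t\}$ of $\Gamma$ is \emph{heavy} if its label $m$ is at least $3$. The element $z_B=(st)^m$ is central in $A_B$, and the \emph{base group}
$$\bar A_B=A_B/\langle z_B\rangle$$
is virtually free. Indeed, it is $\ZZ_2*\ZZ_m$ for odd $m$, and it is the HNN extension $\langle s,b\mid b^{m},[s,b^{m/2}]\rangle$ of a finite group for even $m$. So it acts properly and cocompactly on a locally finite tree.

Suppose that every triangle of $\Gamma$ is reducible. For a heavy edge $B=\{s,t\}$, each element of
$$B^\perp=\lk(s)\cap\lk(t)$$
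is then joined to $s$ and $t$ by edges labeled $2$. Hence every clique $Q$ is partitioned into \emph{blocks}, namely its heavy edges and its remaining single vertices, and $K_Q$ is the direct product of the subgroups of its blocks. In particular $A$ has FC type.

\subsection{Special cube complexes}\label{Subsec-special}
For a possibly infinite simplicial graph $\Lambda$, we denote the right-angled Artin group by $R(\Lambda)$. A full subgraph of $\Lambda$ gives a retract of $R(\Lambda)$.

A nonpositively curved cube complex is \emph{special} if and only if it admits a local isometry into the Salvetti complex of some $R(\Lambda)$. One may then take for $\Lambda$ the crossing graph of its hyperplanes (\cite[Theorem 4.2]{HW1}). Products of graphs and covers of special complexes are special. A local isometry between nonpositively curved cube complexes lifts to an embedding of the universal covers with convex image. Finitely many pairwise intersecting convex subcomplexes of a $\CAT(0)$ cube complex have a common vertex; this is the \emph{Helly property}.

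We need two results on finite covers. The first is in \cite{Re}, and in greater generality in \cite{Sh2}. The second is the Virtual Connected Intersection Theorem of Sam Shepherd (\cite{Sh1}), which extends a theorem of \cite{HW3}.

\begin{theorem}\label{Thm-covers}
Let $G$ act freely and cocompactly on a $\CAT(0)$ cube complex $X$, with $G\backslash X$ special.
\begin{enumerate}
\item If each of two subgroups $G_1,G_2\leq G$ acts cocompactly on a convex subcomplex, then $G_1G_2$ is closed in the profinite topology of $G$.
\item Let $Y_1,\cdots,Y_n$ be convex subcomplexes with a common vertex $o$, each cocompact under its stabilizer. Then there is a finite-index subgroup $\dot G\leq G$ such that the complexes $\Stab_{\dot G}(Y_i)\backslash Y_i$ embed into $\dot G\backslash X$, and any two of them have connected intersection.
\end{enumerate}
\end{theorem}

We shall use (2) in the following form. For $a,b\in\dot G$ and any $i,j$,
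\begin{equation}\label{pairs}
aY_i\cap bY_j\neq\emptyset\ \Longrightarrow\ aY_i=gY_i\textrm{ and }bY_j=gY_j\textrm{ for some }g\in\dot G.
\end{equation}
To see this, note that the $\dot G$-translates of each $Y_i$ are equal or disjoint. Take a vertex of $aY_i\cap bY_j$, and join its image to the image of $o$ within the intersection downstairs. The lifted path stays in $aY_i\cap bY_j$ and ends at some $go$. This $g$ is as required.

\subsection{Coset complexes}\label{Subsec-coset}
Suppose that every triangle of $\Gamma$ is reducible, and let $K$ be $A$ or $W$. The \emph{coset complex} $X_K$ has a vertex for each coset $gK_Q$, where $Q$ is a possibly empty clique. Its cubes are the intervals $[gK_Q,gK_{Q'}]$, for $Q\subset Q'$. We direct each edge from the smaller coset to the larger, and identify $g\in K$ with the vertex $gK_\emptyset$. Thus $X_A$ is the Deligne complex and $X_W$ is the Davis complex, with their cubical structures. Both are simply connected (\cite{CD,Da}). The stabilizer of a cube fixes it pointwise.

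The outgoing edges at the vertex $K_Q$ correspond to the generators adjacent to all of $Q$. The incoming edges start at the cosets $gK_{Q-\{s\}}$, where $s\in Q$ and $g$ lies in the subgroup of the block of $s$. The link of $K_Q$ is the join of the following factors:
\begin{itemize}
\item the flag complex of the subgraph of $\Gamma$ on the generators adjacent to all of $Q$;
\item for each block $\{s\}$, the discrete set $K_s$;
\item for each block $\{s,t\}$, the bipartite graph on the cosets of $K_t$ and of $K_s$ in $K_{\{s,t\}}$, in which intersecting cosets are adjacent.
\end{itemize}
The links are flag, so $X_K$ is $\CAT(0)$ (cf.~\cite[Theorem 4.3.5]{CD}).

\subsection{Quasi-projective groups}\label{Subsec-qp}
A group is \emph{quasi-projective} if it is the fundamental group of a smooth connected complex quasi-projective variety $M$. Such groups are finitely generated, and the property passes to finite-index subgroups.

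Consider the variety of characters $\chi:\pi_1(M)\to\CC^*$ with $H^1(\pi_1(M);\CC_\chi)\neq0$. By a theorem of Donu Arapura (\cite{Ar}), each of its positive-dimensional components through the trivial character consists of the characters pulled back along some surjective morphism $M\to\Sigma$ with connected general fiber. Here $\Sigma$ is a smooth curve of negative Euler characteristic. We need a well-known consequence.

\begin{lemma}\label{fibration}
Let $G$ be quasi-projective, and let $\rho:G\to F$ be a surjection onto a nonabelian free group. Then $\ker\rho$ contains a finitely generated normal subgroup $N$ of $G$ such that $G/N$ contains no $\ZZ^2$.
\end{lemma}

\begin{proof}
The characters that factor through $F$ form a connected torus in the variety above. So they are pulled back along one such morphism $M\to\Sigma$. Let $N\leq G$ be the image of the fundamental group of a general fiber; it is finitely generated. The morphism is a fiber bundle over the complement of a finite set. Restoring the remaining fibers kills the meridians of their components, which project to powers of loops around the punctures. Hence $N$ is normal, and $G/N$ is the group of a hyperbolic $2$-orbifold, which contains no $\ZZ^2$. Finally, $\rho(N)$ is a finitely generated normal subgroup of $F$ lying in $[F,F]$, so it is trivial.
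\end{proof}

\section{Separating systems and virtual retractions}\label{Sec-Sep}

Throughout this section and the next, every triangle of $\Gamma$ is assumed to be reducible. We first give an embedding criterion, which applies to both $A$ and $W$ (Lemma \ref{criterion}). Applied to $W$, it makes Theorem \ref{Thm-covers} available on the Davis complex (Lemma \ref{finiteSystem}). From this we obtain the virtual retractions of $A$ (Proposition \ref{retraction}).

\subsection{Separating systems}\label{Subsec-systems}
Let $K$ be $A$ or $W$.

\begin{definition}\label{system}
A \emph{separating system} for $K$ consists of a homomorphism $\phi:K\to C$ and subgroups $C_s\leq C$, for $s\in S$, such that:
\begin{itemize}
\item[(S1)] $\phi(K_{\lk(s)})\subset C_s$ for every $s\in S$;
\item[(S2)] $K_s\cap\phi^{-1}(C_s)=\{1\}$ for every $s\in S$;
\item[(S3)] $K_{\{s,t\}}\cap\phi^{-1}(C_sC_t)=K_tK_s$ for every heavy edge $\{s,t\}$.
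\end{itemize}
\end{definition}

Taking inverses shows that (S3) is symmetric in $s$ and $t$. For a heavy edge we also have:
\begin{equation}\label{single}
K_{\{s,t\}}\cap\phi^{-1}(C_s)=K_t.
\end{equation}
Indeed, an element of the left-hand side is some $t^as^b$ by (S3), and then $s^b=1$ by (S1) and (S2).

A separating system determines a simplicial graph $\Lambda$. Its vertices are the pairs $(s,cC_s)$, where $s\in S$ and $c\in C$. Two vertices $(s,cC_s)$ and $(t,c'C_t)$ are adjacent if $s,t$ are adjacent in $\Gamma$ and $cC_s\cap c'C_t\neq\emptyset$. The group $C$ acts on $\Lambda$, and hence on $R(\Lambda)$. The resulting group $R(\Lambda)\rtimes C$ is a graph-wreath product in the sense of \cite{KM}. The next lemma is an equivariant form of the hyperplane labeling of \cite{HW1}.

\begin{lemma}\label{criterion}
For any separating system, there is a $\ker\phi$-invariant local isometry from $X_K$ to the Salvetti complex of $R(\Lambda)$, and $K$ embeds into $R(\Lambda)\rtimes C$.
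\end{lemma}

\begin{proof}
Label the directed edge from $gK_Q$ to $gK_{Q\cup\{s\}}$ by $(s,\phi(g)C_s)$. This is well defined by (S1), since $Q\subset\lk(s)$. In a cube, parallel edges have the same label and direction, and non-parallel edges have adjacent labels. So the labeling defines a cubical map to the Salvetti complex. An element $h\in K$ carries an edge labeled $\omega$ to an edge labeled $\phi(h)\omega$.

The links of $X_K$ are flag. To get a local isometry, it therefore suffices to check two things at each vertex $K_Q$: distinct edges have distinct labels, and edges with adjacent labels span a square.

Distinct edges at $K_Q$ with the same first coordinate $s$ must both be incoming. They start at $gK_{Q-\{s\}}$ and $g'K_{Q-\{s\}}$, with $g,g'$ in the subgroup of the block of $s$. If the labels were equal, (S2) or \eqref{single} would give $g^{-1}g'\in K_{Q-\{s\}}$, so the edges would coincide.

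Now take two edges with adjacent labels. If they belong to different join factors of the link, they span a square. The same holds if both are outgoing, as their generators are adjacent in $\Gamma$. Otherwise they start at $gK_{Q-\{s\}}$ and $g'K_{Q-\{t\}}$, where $\{s,t\}$ is a block and $g,g'\in K_{\{s,t\}}$. Adjacency says that $\phi(g^{-1}g')\in C_sC_t$. By (S3), $gK_t$ meets $g'K_s$, so the edges span a square.

For $g\in K$, let $\nu(g)\in R(\Lambda)$ be the element read along any edge path from the vertex $1$ to the vertex $g$. By equivariance of the labels, $g\mapsto(\nu(g),\phi(g))$ is a homomorphism into $R(\Lambda)\rtimes C$. The local isometry lifts to an embedding of $X_K$, so $\nu$ is injective.
\end{proof}

\subsection{A finite separating system for $W$}\label{Subsec-finite}
For a finite quotient $\bar W$ of $W$, we mark the images of elements and subgroups with a bar.

\begin{lemma}\label{finiteSystem}
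There is a finite quotient $W\to\bar W$ which forms a separating system with the subgroups $\bar W_{\lk(s)}$. Its kernel $W_0$ acts freely and cocompactly on $X_W$, with special quotient.
\end{lemma}

\begin{proof}
Let $\RR^S$ have the basis $\{\alpha_u\}$ and the symmetric form with $\langle\alpha_u,\alpha_u\rangle=2$, with $\langle\alpha_u,\alpha_v\rangle=-2\cos(\pi/m_{uv})$ for adjacent $u,v$, and with $\langle\alpha_u,\alpha_v\rangle=-2$ otherwise. Fix $t\in S$. Let each $u\in S$ act by the affine reflection:
$$u\cdot p\,=\,p+\left(\delta_{ut}-\langle\alpha_u,p\rangle\right)\alpha_u.$$
For adjacent $u,v$, the form is positive definite on the plane spanned by $\alpha_u$ and $\alpha_v$. So the two reflections have a common fixed point in that plane. Centered at this point they are the standard linear reflections, whose product has order $m_{uv}$. We have thus defined an action of $W$.

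Each generator $u$ changes only the $\alpha_u$-coordinate, and each $u\neq t$ fixes $0$. So $W_{\lk(t)}$ fixes $0$, whereas $t\cdot0=\alpha_t$. If $B=\{s,t\}$ is heavy, it also follows that the $\alpha_s$-coordinate of $w\cdot0$ vanishes for all $w\in W_{\lk(s)}W_{\lk(t)}$. On the other hand, $W_B\cdot0$ lies on a circle in the plane of $\alpha_s$ and $\alpha_t$, and the stabilizer of $0$ in $W_B$ is $W_s$. The circle meets the line $\RR\alpha_t$ only at $0$ and $\alpha_t$. Hence the $\alpha_s$-coordinate of $x\cdot0$ is nonzero for each $x\in W_B-W_tW_s$.

All these actions are defined over the ring $\mathcal O$ generated by the algebraic integers $2\cos(\pi/m_{uv})$, which is a finitely generated free abelian group. Choose $n\geq2$ so that none of the finitely many nonzero coordinates just found lies in $n\mathcal O$. Let $W_0$ be the common kernel of the actions on $(\mathcal O/n\mathcal O)^S$, as $t$ runs over $S$. The previous paragraph gives (S2) and (S3) for $\bar W=W/W_0$, and (S1) is clear.

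An element of $W_0$ that stabilizes a cube fixes a vertex and preserves the labels of Lemma \ref{criterion}. Since the labels at each vertex are distinct, it fixes all of $X_W$, and so it is trivial. The quotient $W_0\backslash X_W$ is compact, and it is special by Lemma \ref{criterion}.
\end{proof}

We fix $\bar W$ and $W_0$ from now on.

\subsection{Virtual retractions}\label{Subsec-retraction}
Godelle and Paris retracted the Salvetti complex of the pure Artin group onto that of a parabolic subgroup (\cite{GP}, cf.~\cite{CP}). When $W$ is infinite, this concerns a subgroup of infinite index. We need a periodic version. For $U\leq W$, the group $A$ acts on $U\backslash W$ on the right through $W$.

\begin{prop}\label{retraction}
Let $B=\{s,t\}$ be a heavy edge. There are a finite-index subgroup $U\leq W$ and a map $\kappa:(U\backslash W)\times A\to A_B$ such that:
\begin{enumerate}
\item $\kappa(p,gh)=\kappa(p,g)\,\kappa(pg,h)$ for all $p,g,h$;
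\item $\kappa(U,g)=g$ for all $g\in A_B$;
\item $\kappa(Uw,g)\in A_t$ for all $w\in W_BW_{\lk(s)}$ and $g\in A_{\lk(s)}$, and likewise with $s$ and $t$ exchanged.
\end{enumerate}
\end{prop}

The proof takes up the rest of this section. Note that $W_{B\cup B^\perp}=W_B\times W_{B^\perp}$. Given a subgroup $\dot W\leq W$, we put:
$$\marks=\dot W\,W_{B\cup B^\perp},\qquad\res_s=\dot W\,W_B\,W_{\lk(s)},\qquad\res_t=\dot W\,W_B\,W_{\lk(t)}.$$
Then $\marks\subset\res_s\cap\res_t$. Call a panel \emph{colored} if its reflection is $\dot W$-conjugate to a reflection of $W_B$. Call a polygon \emph{marked} if it is $wW_B$ for some $w\in\marks$. All vertices of a marked polygon lie in $\marks$, and all its panels are colored.

\begin{lemma}\label{coloring}
There is a finite-index subgroup $\dot W\leq W$ with the following properties.
\begin{itemize}
\item[(P1)] A polygon having two colored panels with distinct reflections is marked.
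\item[(P2)] If $w\in\res_s$, $u\in\lk(s)$, and $wW_u$ is colored, then $u=t$ and $w\in\marks$. The same holds with $s$ and $t$ exchanged.
\item[(P3)] $\res_s\cap\res_t=\marks$.
\end{itemize}
\end{lemma}

\begin{proof}
For each reflection $r\in W_B$, let $H_r$ be its fixed set in $X_W$. This is a convex subcomplex. It determines $r$, since it contains a vertex with stabilizer $\langle r\rangle$.

For $x\in W_B$, let $N_{x,s}$ be the carrier of the hyperplane dual to the edge from $x$ to $xW_s$. This is also a convex subcomplex. Its vertices are the cosets $wW_Q$ and $wW_{Q\cup\{s\}}$, where $w\in xW_{\lk(s)}$ and $Q\subset\lk(s)$ is a clique. Define $N_{x,t}$ likewise.

All these subcomplexes contain the vertex $o=W_B$. Their $W$-translates form a locally finite family, so each is cocompact under its stabilizer in $W_0$. By Lemma \ref{finiteSystem} and Theorem \ref{Thm-covers} (2), they satisfy \eqref{pairs} for some finite-index subgroup $\dot W\leq W_0$. The three properties are invariant under $\dot W$, so we may translate by $\dot W$ when checking them.

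A polygon as in (P1) is a vertex of $X_W$ lying in two distinct $\dot W$-translates of the $H_r$'s. By \eqref{pairs}, we may assume that it lies in $H_r\cap H_{r'}$ with $r\neq r'$. It suffices to show that every vertex of $H_r\cap H_{r'}$ has the form $wW_Q$ with $B\subset Q$ and $w\in W_{B\cup B^\perp}$. This subcomplex is connected and contains $o$, which has the required form. The form is clearly kept along outgoing edges. Suppose that $wW_Q$ has this form, and that $w'W_{Q-\{u\}}\subset wW_Q$ is also fixed by $r$ and $r'$. Since $Q\subset B\cup B^\perp$, the element $w'$ lies in $W_{B\cup B^\perp}$, so it normalizes $W_B$. Therefore $W_{Q-\{u\}}\cap W_B$ contains two distinct reflections, which forces $u\notin B$. So the form is kept along incoming edges too.

In (P2), the vertex $wW_u$ lies in a translate of some $H_r$, and in a translate of some $N_{x,s}$ that contains $w$. By \eqref{pairs}, we may assume that $w=xy$ with $y\in W_{\lk(s)}$, and that $wuw^{-1}\in W_B$. Then $yuy^{-1}$ lies in $W_B\cap W_{\lk(s)}=W_t$, so it equals $t$. The neighbors of $t$ in $\lk(s)$ form the set $B^\perp$, and hence:
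$$W_{\lk(s)}\,=\,(W_t\times W_{B^\perp})\,*_{W_{B^\perp}}\,W_{\lk(s)-\{t\}}.$$
This group retracts onto $W_t$ by killing the other generators. It follows that $u=t$, and that $t$ fixes no edge of the Bass--Serre tree. So $y$, which commutes with $t$, fixes the unique vertex fixed by $t$. Thus $y\in W_t\times W_{B^\perp}$ and $w\in\marks$.

In (P3), by \eqref{pairs} we may assume that the given element of $\res_s\cap\res_t$ lies in $xW_{\lk(s)}\cap x'W_{\lk(t)}$, with $x,x'\in W_B$. This set is contained in
$$W_{\{s\}\cup\lk(s)}\cap W_{\{t\}\cup\lk(t)}=W_{B\cup B^\perp}.\qedhere$$
\end{proof}

Fix such a subgroup $\dot W$. We wish to send each colored panel to $s$ or $t$, and the others to $1$. When $m_{st}$ is odd, opposite panels of a marked polygon must receive different letters, so the letter cannot depend only on the reflection. A parity function makes the choice.

\begin{lemma}\label{lettering}
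There are a subgroup $U\leq\dot W$ of index at most $2$ and a $U$-invariant function $\lambda$ from panels to $\{1,s,t\}$ such that:
\begin{enumerate}
\item on a marked polygon, $\lambda$ alternates between $s$ and $t$, and on the polygon $W_B$ it assigns to each panel its type;
\item on any other polygon, $\lambda$ takes equal values on opposite panels, and differs from $1$ on at most one opposite pair;
\item for $x\in W_B$, the panels contained in $xW_{\lk(s)}$ have values in $\{1,t\}$, and those contained in $xW_{\lk(t)}$ have values in $\{1,s\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi:W\to\ZZ_2$ be the indicator function of $\res_s$. Note that $\chi(wu)=\chi(w)$ for $u\in\lk(s)$. Define $\epsilon:W\to\ZZ_2$ by $\epsilon(1)=0$ and:
$$\epsilon(ws)=\epsilon(w)+\chi(w)+\chi(ws),\qquad\epsilon(wu)=\epsilon(w)\ \textrm{ for }u\neq s.$$
The increment across a panel does not depend on the direction. Around a polygon of type $\{s,u\}$, the increments add up to the sum of $\chi$ over its vertices. This is zero, as the vertices are paired by the panels of type $u$. Around other polygons all increments vanish. So $\epsilon$ is well defined.

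Since $\chi$ is $\dot W$-invariant, we have $\epsilon(gw)=\epsilon(g)+\epsilon(w)$ for $g\in\dot W$. Let $U$ be the kernel of $\epsilon|_{\dot W}$. Extend $\epsilon$ to panels by:
$$\epsilon(wW_s)=\epsilon(w)+\chi(w),\qquad\epsilon(wW_u)=\epsilon(w)\ \textrm{ for }u\neq s.$$
These values do not depend on the choice of $w$ in the panel. Two distinct panels at a vertex $w$ have different values exactly when one of them has type $s$ and $w\in\res_s$.

Put $\lambda(e)=1$ if the panel $e$ is not colored. For colored $e$, put $\lambda(e)=t$ if $\epsilon(e)=0$, and $\lambda(e)=s$ if $\epsilon(e)=1$. This function is $U$-invariant.

All vertices of a marked polygon lie in $\res_s$, so $\lambda$ alternates there. Also $\epsilon$ vanishes on the vertices of $W_B$. This proves (1).

By (P1), an unmarked polygon has at most one opposite pair $e,e'$ of colored panels. We must show $\epsilon(e)=\epsilon(e')$. This is clear unless the polygon has type $\{s,u\}$ for some $u\in\lk(s)$. In that case, $\epsilon(e)+\epsilon(e')$ is the parity of the number of vertices in $\res_s$ on one of the two arcs between $e$ and $e'$. Let $w$ be such a vertex. The panel $wW_u$ is neither $e$ nor $e'$, since otherwise the polygon would be marked by (P2). So $wu$ lies on the same arc, and also in $\res_s$. These vertices therefore come in pairs, which proves (2).

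The coset $xW_{\lk(s)}$ contains no panel of type $s$, so $\epsilon$ vanishes on all its vertices and panels. This proves the first half of (3). By (P3), a vertex of $xW_{\lk(t)}$ lies in $\res_s$ if and only if it lies in $\marks$. As $\marks s=\marks$, it follows that $\epsilon$ vanishes on all vertices of this coset. By (P2), each colored panel in it has type $s$ and has its vertices in $\marks$. Such a panel has $\epsilon=1$, which proves the second half.
\end{proof}

\begin{proof}[Proof of Proposition \ref{retraction}]
Set $\kappa(Uw,u)=\lambda(wW_u)\in A_B$ for $u\in S$, and extend $\kappa$ to the free group on $S$ by the rule (1). Starting from any vertex, the two sides of an Artin relation trace the two halves of a polygon. If the polygon is marked, $\lambda$ reads along them the two sides of the relation of $A_B$. Otherwise it reads the same element of $\{1,s,t\}$ along both, because each half contains one panel from each opposite pair. So $\kappa$ descends to $A$. Properties (2) and (3) follow from Lemma \ref{lettering} (1) and (3).
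\end{proof}

\section{Virtual special cubulation}\label{Sec-Cub}

We now combine the retractions with cohomology classes to prove the main implication.

\begin{prop}\label{embedding}
If every triangle of $\Gamma$ is reducible, then $A$ virtually embeds into a finitely generated right-angled Artin group.
\end{prop}

Call a separating system \emph{convex} if $C$ acts properly and cocompactly on a $\CAT(0)$ cube complex $X$ so that:
\begin{itemize}
\item some finite-index subgroup of $C$ acts freely with special quotient;
\item each $C_s$ acts cocompactly on a convex subcomplex $Y_s$, and the $Y_s$'s have a common vertex.
\end{itemize}
We construct such a system for $A$, and then show that convexity forces $R(\Lambda)\rtimes C$ to be virtually special.

\subsection{A convex separating system for $A$}\label{Subsec-convex}
The complex $X$ will be a product of trees with a Euclidean space, like the cubulated Seifert pieces of \cite{Li}.

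\medskip\noindent\textbf{Step 1. The bases.}
Let $B=\{s,t\}$ be a heavy edge. Take $U$ and $\kappa$ from Proposition \ref{retraction}, and write $\Omega_B=U\backslash W$. Let $C^B$ be the group of monomial $\Omega_B\times\Omega_B$ matrices over the base group $\bar A_B$. By Proposition \ref{retraction} (1), there is a homomorphism
$$\phi^B:A\to C^B,$$
where $\phi^B(g)$ has the image of $\kappa(p,g)$ in position $(p,pg)$.

Let $\Omega_{B,s}\subset\Omega_B$ be the image of $W_BW_{\lk(s)}$. Let $C^B_s$ be the subgroup of matrices whose permutation preserves $\Omega_{B,s}$, and whose entries in the rows of $\Omega_{B,s}$ are powers of $t$. Define $\Omega_{B,t}$ and $C^B_t$ symmetrically, and put $C^B_u=C^B$ for $u\notin B$. By Proposition \ref{retraction} (3), $\phi^B(A_{\lk(u)})\subset C^B_u$ for every $u\in S$.

\begin{lemma}\label{bases}
If $g\in A_B$ and $\phi^B(g)\in C^B_sC^B_t$, then $g=t^az_B^ks^b$ for some integers $a,k,b$.
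\end{lemma}

\begin{proof}
Write $\phi^B(g)=\alpha\beta$ with $\alpha\in C^B_s$ and $\beta\in C^B_t$, and let $p\in\Omega_B$ be the trivial coset. The $(p,pg)$-entry of $\phi^B(g)$ is the image of $g$ in $\bar A_B$. It equals $\alpha_{p,q}\beta_{q,pg}$ for some $q$. Since $p\in\Omega_{B,s}$, the first factor is a power of $t$. Since $pg\in\Omega_{B,t}$, we have $q\in\Omega_{B,t}$, so the second factor is a power of $s$.
\end{proof}

\medskip\noindent\textbf{Step 2. The cohomology classes.}
It remains to detect the fibers $z_B$. Let $\ZZ^{\bar W}$ have the basis $\{e_{\bar w}\}$, which $\bar W$ permutes by conjugation. Define:
$$\phi^0:A\to C^0=\ZZ^{\bar W}\rtimes\bar W,\qquad u\mapsto(e_{\bar u},\bar u).$$
This is a homomorphism, since both sides of the relation of an edge $\{u,v\}$ have translation part $\sum e_{\bar r}$, summed over the reflections $r$ of $W_{\{u,v\}}$. It is a finite version of the classical abelianization of the pure Artin group. Its coordinates are first cohomology classes of the kernel of $A\to\bar W$. We put:
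$$C^0_s=\ZZ^{\bar W_{\lk(s)}}\rtimes\bar W_{\lk(s)},$$
which contains $\phi^0(A_{\lk(s)})$.

\begin{lemma}\label{classes}
Let $k\neq0$. Then $\phi^0(s^k)\notin C^0_s$ for every $s\in S$, and $\phi^0(z_B^k)\notin C^0_sC^0_t$ for every heavy edge $B=\{s,t\}$.
\end{lemma}

\begin{proof}
The translation part of $\phi^0(s^k)$ is $ke_{\bar s}$, and $\bar s\notin\bar W_{\lk(s)}$ by Lemma \ref{finiteSystem}. This is the first claim.

The element $\phi^0(z_B^k)$ is the translation by $2k\sum e_{\bar r}$, summed over the reflections $r$ of $W_B$. Suppose that it equals $(\xi,\bar x)(\eta,\bar x^{-1})$, with the factors in $C^0_s$ and $C^0_t$. Then $\bar x\in\bar W_{\lk(t)}$, so the vector $\xi+\bar x\cdot\eta$ is supported in $\bar W_{\lk(s)}\cup\bar W_{\lk(t)}$. Since $m_{st}\geq3$, the reflection $sts$ is neither $s$ nor $t$. By \eqref{single} for $W\to\bar W$, its image lies outside that union. This is a contradiction.
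\end{proof}

\medskip\noindent\textbf{Step 3. The product.}
With $B$ running over the heavy edges, let:
$$C=C^0\times\prod_BC^B,\qquad C_s=C^0_s\times\prod_BC^B_s,\qquad\phi=\left(\phi^0,(\phi^B)_B\right).$$

\begin{lemma}\label{convexSystem}
These data form a convex separating system for $A$.
\end{lemma}

\begin{proof}
We have seen (S1) in every factor, and Lemma \ref{classes} gives (S2). Suppose that $B=\{s,t\}$ is heavy, $g\in A_B$, and $\phi(g)\in C_sC_t$. By Lemma \ref{bases}, $g=t^az_B^ks^b$. As $\phi(t)\in C_s$ and $\phi(s)\in C_t$, we get $\phi(z_B^k)\in C_sC_t$. So $k=0$ by Lemma \ref{classes}. The reverse inclusion in (S3) follows from (S1).

Let $\bar A_B$ act properly and cocompactly, without inversions, on a locally finite tree $T_B$ with a base vertex $o_B$. Then $C$ acts properly and cocompactly on:
$$X=\RR^{\bar W}\times\prod_BT_B^{\,\Omega_B}.$$
Choose free subgroups $F_B\leq\bar A_B$ of finite index. The finite-index subgroup $\ZZ^{\bar W}\times\prod_BF_B^{\,\Omega_B}$ acts freely on $X$. Its quotient is a product of finite graphs, so it is special.

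We define $Y_s$ as a product. In $\RR^{\bar W}$, take the coordinate subspace $\RR^{\bar W_{\lk(s)}}$. For each heavy edge $B=\{s,t\}$ at $s$, and each coordinate in $\Omega_{B,s}$, take the subtree of $T_B$ spanned by $\langle t\rangle\cdot o_B$. In all other coordinates take the whole tree. Then $Y_s$ is convex, and $C_s$ acts cocompactly on it. Each $Y_s$ contains the vertex with coordinates $0$ and $o_B$.
\end{proof}

\subsection{Virtual specialness of $R(\Lambda)\rtimes C$}\label{Subsec-wreath}
The graph $\Lambda$ is usually infinite. We pass to a finite-index subgroup of $C$ for which it can be recovered from a finite graph.

\begin{lemma}\label{wreath}
For a convex separating system, $R(\Lambda)\rtimes C$ virtually embeds into a finitely generated right-angled Artin group.
\end{lemma}

\begin{proof}
Let $G\leq C$ have finite index and act freely on $X$ with special quotient. For a vertex $\omega=(s,cC_s)$ of $\Lambda$, put $Z_\omega=cY_s$. The stabilizer $G_\omega$ of $\omega$ acts cocompactly on $Z_\omega$, and any bounded set meets $Z_\omega$ for only finitely many $\omega$. If $\omega,\omega'$ are adjacent, then $Z_\omega$ meets $Z_{\omega'}$, because the $Y_s$'s have a common vertex.

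We claim that some finite-index normal subgroup $G_0\leq G$ satisfies:
\begin{itemize}
\item[(a)] if $\omega\neq\omega'$ and $Z_\omega$ meets $Z_{\omega'}$, then $\omega\notin G_0\omega'$;
\item[(b)] if $\omega,\omega'$ are not adjacent and $Z_\omega$ meets $Z_{\omega'}$, then no element of $G_0\omega'$ is adjacent to $\omega$;
\item[(c)] if a hyperplane $H$ is dual to an edge with exactly one endpoint in $Z_\omega$, then no element of $G_0H$ crosses $Z_\omega$.
\end{itemize}
There are finitely many $G$-orbits of pairs $(\omega,\omega')$ and $(\omega,H)$ to consider, and by normality it suffices to treat one pair from each. The neighbors of $\omega$ form finitely many $G_\omega$-orbits, as do the hyperplanes crossing $Z_\omega$. So for each pair, the elements of $G$ to be avoided form finitely many double cosets $G_\omega gG_{\omega'}$ or $G_\omega g\,\Stab_G(H)$. None of them contains $1$; in (c) this holds because $Z_\omega$ is convex. They are closed in the profinite topology by Theorem \ref{Thm-covers} (1), and the claim follows.

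Let $\Delta_0$ be the crossing graph of the hyperplanes of $G_0\backslash X$. Specialness gives an embedding $\psi:G_0\to R(\Delta_0)$, and a $\psi$-equivariant embedding $f$ of $X$ onto a convex subcomplex of the universal cover of the Salvetti complex. We identify the vertices of that cover with $R(\Delta_0)$.

Enlarge $\Delta_0$ to a finite graph $\Delta$ by adding a vertex $[\omega]$ for each $G_0$-orbit of vertices of $\Lambda$. Join $[\omega]$ to the images of the hyperplanes that cross $Z_\omega$. Join $[\omega]$ to $[\omega']$ if the orbits have adjacent representatives. By (a), this creates no loops. Let $L_{[\omega]}\leq R(\Delta_0)$ be generated by the neighbors of $[\omega]$ in $\Delta_0$.

Let $\Lambda'$ be the graph with vertices $([\omega],cL_{[\omega]})$, for $c\in R(\Delta_0)$. Two of them are adjacent if their first coordinates are adjacent in $\Delta$ and their cosets meet. Every edge of $\Lambda'$ is a translate of one in which both cosets contain $1$. Hence $R(\Lambda')\rtimes R(\Delta_0)$ is presented by adjoining to $R(\Delta_0)$ a generator for each $[\omega]$, which commutes with $L_{[\omega]}$ and with the adjacent new generators. In other words:
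$$R(\Lambda')\rtimes R(\Delta_0)\,\cong\,R(\Delta).$$

The vertices of $f(Z_\omega)$ lie in a single coset $D_\omega$ of $L_{[\omega]}$. This coset spans a convex subcomplex, whose preimage in $X$ is convex and contains $Z_\omega$. By (c), no edge of the preimage has exactly one endpoint in $Z_\omega$. Therefore $f^{-1}(D_\omega)$ is exactly the vertex set of $Z_\omega$.

The map $\omega\mapsto([\omega],D_\omega)$ from $\Lambda$ to $\Lambda'$ is $\psi$-equivariant and preserves adjacency. It is injective: vertices with the same image lie in one orbit and have the same $Z_\omega$, so they coincide by (a). Finally, suppose that the images of $\omega$ and $\omega'$ are adjacent. Then $f(X)$ and the subcomplexes spanned by $D_\omega$ and $D_{\omega'}$ meet pairwise. By the Helly property, $Z_\omega$ meets $Z_{\omega'}$. Hence $\omega$ and $\omega'$ are adjacent by (b).

We have shown that $\Lambda$ embeds equivariantly as a full subgraph of $\Lambda'$. So the finite-index subgroup $R(\Lambda)\rtimes G_0$ embeds into $R(\Delta)$.
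\end{proof}

Proposition \ref{embedding} now follows from Lemmas \ref{convexSystem}, \ref{criterion} and \ref{wreath}.

\section{Spherical and Euclidean triangles}\label{Sec-Obs}

A triangle that is neither reducible nor hyperbolic has one of the spherical labelings $(2,3,3)$, $(2,3,4)$, $(2,3,5)$, or one of the Euclidean labelings $(2,3,6)$, $(2,4,4)$, $(3,3,3)$. Each of them is an obstruction.

\begin{prop}\label{obstruction}
If $\Gamma$ contains a triangle that is neither reducible nor hyperbolic, then $A$ does not virtually embed into a finitely generated right-angled Artin group.
\end{prop}

For braid groups, see \cite{WY}. The method below follows the one used for K\"ahler groups in \cite{Py}, with Lemma \ref{fibration} as the geometric input.

\begin{lemma}\label{subdirect}
Let $G$ be a quasi-projective subgroup of $R(\Delta)$, with $\Delta$ finite. Then some finite-index subgroup $G'\leq G$ has finitely many normal subgroups $N_a$ with trivial intersection, such that no $G'/N_a$ contains $\ZZ^2$.
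\end{lemma}

\begin{proof}
For a vertex $a$ of $\Delta$, let $T_a$ be the tree dual to the hyperplanes labeled $a$ in the universal cover of the Salvetti complex. Every nontrivial element of $R(\Delta)$ is hyperbolic on some $T_a$: take for $a$ any letter of a cyclically reduced conjugate. So it suffices to find, for each $a$, a normal subgroup $N$ of a finite-index subgroup of $G$, such that $N$ has no element hyperbolic on $T_a$ and the quotient contains no $\ZZ^2$. Intersecting the finite-index subgroups then gives $G'$.

Fix $a$. For a finite-index normal subgroup $E\leq R(\Delta)$, consider the natural map $\rho_E:E\to\pi_1(E\backslash T_a)$ to a free group. Its kernel is generated by the elliptic elements of $E$. Thus $E'\leq E$ implies $\ker\rho_{E'}\leq\ker\rho_E$.

The edge stabilizers of $T_a$ are retracts of a residually finite group, so they are separable. The axis of a hyperbolic element $g$ has finitely many $\langle g\rangle$-orbits of pairs of consecutive edges. Hence it immerses in $E\backslash T_a$ for all sufficiently deep $E$. For such $E$, no nontrivial power of $g$ lies in $\ker\rho_E$.

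If $G$ has no hyperbolic element, take $N=G$. Otherwise choose $E$ so that $\rho_E(G\cap E)$ is nontrivial, and nonabelian if that is possible. In the nonabelian case, let $N$ be the normal subgroup of $G\cap E$ given by Lemma \ref{fibration}. In the other case, let $N=G\cap\ker\rho_E$. Either way, $(G\cap E)/N$ contains no $\ZZ^2$.

Take any deeper subgroup $E'\leq E$. Then $\rho_{E'}(N\cap E')$ is normal in the free group $F'=\rho_{E'}(G\cap E')$. It has infinite index, as the quotient maps onto $\rho_E(G\cap E')$. It is finitely generated, because $N$ is finitely generated in the first case and $F'$ is cyclic in the second. So it is trivial. Since $E'$ is arbitrary, $N$ has no hyperbolic element.
\end{proof}

\begin{proof}[Proof of Proposition \ref{obstruction}]
Let $J\subset S$ span the triangle, and let $B=\{s,t\}\subset J$ be heavy. We first find in $A_J$ a subgroup $G$ that is quasi-projective, is acylindrically hyperbolic, and contains $\ZZ^2$.

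In the spherical case, the kernel of $A_J\to W_J$ is the fundamental group of the complement of the reflection arrangement in $\CC^3$ (\cite{Bri}). It splits as $\ZZ\times G$, where $G$ is the fundamental group of the projectivized complement, and the factor $\ZZ$ has finite index in the infinite cyclic center of $A_J$. So $G$ embeds with finite index in the central quotient of $A_J$, which is acylindrically hyperbolic (\cite{CW}). The commuting elements $s^2$, $z_B$ and a generator of $\ZZ$ are independent in the first homology of the complement. Hence $G$ contains $\ZZ^2$.

In the Euclidean case, remove the complexified mirrors of $W_J$ from $\CC^2$. The quotient of the result by $W_J$ has fundamental group $A_J$ (\cite{Ng,vdL}). The quotient by the translation lattice is a finite cover, and it is the complement of finitely many algebraic curves in $(\CC^*)^2$. Let $G$ be its fundamental group. It is acylindrically hyperbolic by \cite{Ca}, and it contains a finite-index subgroup of $\langle s,z_B\rangle\cong\ZZ^2$.

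Suppose that $A$ virtually embeds into a finitely generated right-angled Artin group. Then Lemma \ref{subdirect} applies to a finite-index subgroup of $G$. The resulting group $G'$ is torsion-free and acylindrically hyperbolic. Each $N_a$ is nontrivial, since $G'$ contains $\ZZ^2$. As their intersection is trivial, $G'$ has two infinite normal subgroups that meet trivially, and these generate a normal direct product. However, an infinite normal subgroup of an acylindrically hyperbolic group is acylindrically hyperbolic, and such a group is never a direct product of two infinite groups (\cite{Os}). This is a contradiction.
\end{proof}

\section{Proof of the main theorem}\label{Sec-mainProof}

It remains to put the results together.

\begin{proof}[Proof of Theorem \ref{main}]
The implication (1) $\Rightarrow$ (3) is Proposition \ref{embedding}. Since $\Gamma$ has no hyperbolic triangle, (3) $\Rightarrow$ (1) is Proposition \ref{obstruction}.

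For (3) $\Rightarrow$ (2), take the cover of the Salvetti complex that corresponds to the embedded subgroup. For (2) $\Rightarrow$ (3), the local isometry of Subsection \ref{Subsec-special} embeds a finite-index subgroup of $A$ into some $R(\Lambda)$. This subgroup is finitely generated, so its image involves only finitely many vertices of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mainCor}]
By Proposition \ref{embedding}, a finite-index normal subgroup $A'\leq A$ embeds into $R(\Delta)$ with $\Delta$ finite. Then $A$ embeds into the wreath product $R(\Delta)\wr(A/A')$. This group acts properly on a finite product of copies of the universal cover of the Salvetti complex, which is locally finite and finite-dimensional. The Haagerup property follows (\cite{NR}). Finally, $R(\Delta)$ is virtually RFRS (\cite{Ag}) and linear over $\ZZ$ (\cite{DJ}). Both properties pass to subgroups and to finite-index overgroups.
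\end{proof}

\end{document}
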